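\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Av}{\operatorname{Av}_E}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\avg}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

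\title{\bf A sharp criterion for universality of Wigner-type matrices\\ and the classification of their bulk statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric $N\times N$ random matrices with independent centered entries whose variances $s_{ij}$ are at most of order $1/N$. No lower bound on the individual variances, no primitivity and no block structure is assumed. Near a regular bulk energy we prove that the local eigenvalue statistics are those of the GOE if and only if the total variance across every macroscopic cut of the index set tends to infinity, however slowly. The same condition is equivalent to equidistribution of the eigenvectors. When it fails, we identify every subsequential limit. Each is the spectrum of a network of finitely many sine processes joined by point contacts and tunnel junctions. The parameters of the network are explicit functions of the variances and do not otherwise depend on the laws of the entries. The results hold for most energies in any shrinking window that is wider than the eigenvalue spacing by a diverging factor.
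\end{abstract}

{\small\noindent{\bf Keywords:} Local spectral statistics, Variance profile, Thouless conductance, Quantum ergodicity\\
{\bf AMS Subject Classification:} 60B20, 15B52}

\tableofcontents

\section{Introduction}

According to Wigner's universality hypothesis, the local eigenvalue statistics of a large random matrix $H$ are determined by its symmetry class. For independent entries with comparable variances and constant row sums this was proved in a series of works, see \cite{EYY,TV} and the book \cite{EY}. Ajanki, Erd\H os and Kr\"uger \cite{AEK} removed the condition on the row sums. For their \emph{Wigner-type} matrices the diagonal of the resolvent $G(z)=(H-z)^{-1}$ is close to the solution of the \emph{quadratic vector equation} (QVE)
\begin{equation}\label{QVE}
-\frac1{m_i(z)}=z+\sum_js_{ij}m_j(z),\qquad s_{ij}:=\E h_{ij}^2,\qquad \Im z>0,\quad \Im m_i(z)>0 .
\end{equation}
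They proved bulk universality when all variances are bounded above and below by multiples of $1/N$.

Some condition of this kind is needed, because the spectrum of a block diagonal matrix is a superposition of independent spectra. This leaves two questions. For exactly which variance matrices $S=(s_{ij})$ do Wigner--Dyson statistics hold? What replaces them for the others? Physics suggests answers to both. By Thouless's criterion \cite{Th}, Wigner--Dyson statistics should hold when the dimensionless conductance of the system is large. At finite conductance, systems are modelled by chaotic cavities joined by scatterers \cite{MW,GW,Na,Be}.

Since \cite{AEK}, universality has been proved for many models with vanishing variances. Examples are band matrices \cite{YY,ER} and, through their linearizations, polynomials in Wigner matrices \cite{GHW}. These are sufficient conditions for particular structures, in regimes where the conductance is at least a power of $N$. Three works on the transition itself are closest to ours. Stone, Yang and Yin \cite{SYY} coupled finitely many Wigner blocks by a deterministic matrix and located the transition up to factors $N^{\pm\eps}$. M.\ and T.\ Shcherbina \cite{SS} derived the sigma model for the two-point function of a chain of weakly coupled GUE blocks. Ghosal and Remy \cite{GR} constructed the critical limit of a complex Gaussian block band matrix, using its unitary invariance.

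Here we answer both questions for arbitrary real symmetric mean-field profiles, $s_{ij}\lesssim1/N$, and general entry distributions. Theorem~\ref{thm:criterion} shows that Thouless's criterion is necessary and sufficient, with no margin. Theorem~\ref{thm:class} classifies the remaining limits. It shows in particular that independence of the entry distribution survives where Wigner--Dyson statistics do not.

The proof has four steps. We first establish a local law in $L^p$ down to the scale $1/N$, without primitivity and without factors $N^\eps$. For Wigner matrices such bounds go back to \cite{CMS}. Second, we show that the expected squared resolvent obeys Ohm's law across every cut, with an error proportional to the weight of that cut. A level set argument turns this into equidistribution of eigenvectors under an arbitrarily slowly diverging conductance. Third, equidistribution yields the loop equations, which characterize the sine process by a theorem of Bourgade and Huang \cite{BH}. This use of equidistribution was proposed in \cite{BH} and carried out for polynomials in \cite{GHW}. Finally, we cut a general profile into well connected clusters and replace the entries between clusters by a random sample of boundedly many larger entries. This reduces the coupling to finite rank, and the Schur complement formula then produces the network.

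The results have limits. We do not treat profiles beyond the mean-field scale, complex entries, the energy zero, or energies at which some rows are not in the bulk. Convergence is proved for most energies in a short window, and not at every fixed energy.

\subsection{Set-up and main results}

Let $H=H^{(N)}$ be a real symmetric $N\times N$ matrix whose entries $h_{ij}$, $i\le j$, are independent and centered. The QVE \eqref{QVE} has a unique solution, and each $m_i$ is the Stieltjes transform of a probability measure \cite{AEK1}. We fix an energy $\tau$ and {\bf model parameters} $P\ge1$, $\kappa\in(0,1]$ and $(\mu_k)_{k\ge1}$, and we assume the following for all $N$.
\begin{enumerate}
\item[(A)] The profile is {\bf flat}: $s_{ij}\le P/N$ for all $i,j$.
\item[(B)] The entries have {\bf bounded moments}: $\E|h_{ij}|^k\le\mu_ks_{ij}^{k/2}$ for all $i,j,k$.
\item[(C)] The energy $\tau$ is {\bf regular}: $|\tau|\ge2\kappa$, and
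\[
\kappa\le\Im m_i(z)\le|m_i(z)|\le\kappa^{-1}\qquad\text{for all $i$, if } |\Re z-\tau|\le\kappa,\ 0<\Im z\le1 .
\]
\end{enumerate}

\begin{remark}[Regular energies]
Condition (C) says that $\tau$ is in the bulk for every row. It does not restrict the connectivity of $S$. If $S$ is stochastic, then every $\tau$ with $0<|\tau|<2$ is regular, even for reducible or bipartite $S$. Under the assumptions of \cite{AEK}, every $\tau\ne0$ at which the density of states is bounded below is regular, by Theorem~4.1 there.
\end{remark}

By Lemma~\ref{lem:stab} below, $m_i$ extends continuously to $\tau$. We write
\[
m_i(\tau)=r_i+\ii v_i,\qquad \nu:=\frac1N\sum_iv_i,
\]
so that $\nu/\pi$ is the density of states at $\tau$. Let $\lambda_k$ and $\psi_k$ be the eigenvalues and real orthonormal eigenvectors of $H$. For an energy $E$ we set
\begin{equation}\label{micro}
x_k:=\nu N(\lambda_k-E),\qquad \Xi_N:=\sum_k\delta_{x_k},\qquad
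\xi_N(w):=\sum_k\frac1{x_k-w}-\frac1{\nu N}\sum_ir_i .
\end{equation}
The bulk limit of the GOE, normalized to have intensity $1/\pi$, is denoted by $\Sine$. Point processes carry the vague topology, and analytic functions carry the topology of locally uniform convergence.

\begin{definition}[Most energies]
Fix any windows $I_N=[\tau-b_N,\tau+b_N]$ with $b_N\to0$ and $Nb_N\to\infty$, and let $\Av$ denote the average over $E\in I_N$. A convergence holds {\bf for most energies} if there are sets $I_N'\subset I_N$ with $|I_N'|/|I_N|\to1$ such that it holds along every sequence $E=E_N\in I_N'$.
\end{definition}

For sets of indices we write $s(A,B):=\sum_{i\in A,j\in B}s_{ij}$. The {\bf conductance} of the profile is
\begin{equation}\label{conductance}
\mathfrak g_N:=N\min_{0<|A|\le N/2}\frac{s(A,A^c)}{|A|}.
\end{equation}
We identify a vector $f\in\R^N$ with the corresponding diagonal matrix. Equidistribution of the eigenvectors is measured by
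\begin{equation}\label{QL}
Q_L(f,E):=\E\sum_{|x_k|,|x_l|\le L}(\psi_k\cdot\mathring f\psi_l)^2,\qquad
\mathring f:=f-\bar f,\qquad \bar f:=\frac{\sum_if_iv_i}{\sum_iv_i}.
\end{equation}

\begin{theorem}[Criterion for universality]\label{thm:criterion}
Assume \emph{(A)--(C)}. The following statements are equivalent.
\begin{enumerate}
\item[\emph{(i)}] $\mathfrak g_N\to\infty$.
\item[\emph{(ii)}] For most energies, $\Xi_N$ converges in law to $\Sine$.
\item[\emph{(iii)}] For every $L>0$ we have $\sup_{\|f\|_\infty\le1}\Av Q_L(f,E)\to0$.
\end{enumerate}
\end{theorem}

Condition (i) involves neither the energy nor the QVE. Thus universality holds near all regular energies or near none.

We now describe the other limits. Their building block is a matrix Nevanlinna function with Gaussian weights, as in the scattering theory of chaotic cavities \cite{MW,Be}. For rigorous work on the scalar case see \cite{AW,NV}.

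\begin{definition}[Cavity]\label{def:cavity}
Let $\{x_k\}$ be a $\Sine$ process, and let $g_k$ be independent standard Gaussian vectors in $\R^d$. A {\bf cavity with $d$ channels} is the pair of functions on the upper half plane
\begin{equation}\label{cavity}
\xi(w):=\ii+\lim_{K\to\infty}\sum_k\Big(\frac1{x_k-w}-\frac1{x_k-\ii K}\Big),\qquad
M(w):=\xi(w)+\sum_k\frac{g_kg_k^T-1}{x_k-w}.
\end{equation}
The limit exists in probability (see the proof of Proposition~\ref{prp:cavity}). Given the points, the last series has independent centered terms with summable variances.
\end{definition}

\begin{definition}[Network]\label{def:network}
Let $(\xi_a,M_a)$, $a=1,\dots,J$, be independent cavities. Let $\alpha_a>0$ sum to one, and put $M(w):=\bigoplus_aM_a(\alpha_aw)$. For a symmetric unitary matrix $U$ acting on all channels, the {\bf network} with scattering matrix $U$ is
\begin{equation}\label{network}
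\xi_U(w):=\sum_a\alpha_a\xi_a(\alpha_aw)-\partial_w\log\det\Big(1+\frac{1-U}{2\ii}\,\big(M(w)-\ii\big)\Big).
\end{equation}
We use direct sums of two kinds of scattering matrices,
\begin{equation}\label{scatterers}
1+(\ee^{2\ii\theta}-1)\sqrt q\sqrt q^{\,T}\qquad\text{and}\qquad
\begin{pmatrix}\sqrt{1-T}&\ii\sqrt T\\ \ii\sqrt T&\sqrt{1-T}\end{pmatrix}.
\end{equation}
The first is a {\bf contact}. It uses one channel of every cavity, and its parameters are an angle $\theta$ and a probability vector $q\in\R^J$, whose square root is taken entrywise. The second is a {\bf junction} of transmission $T$. It uses one channel in each of two cavities.

Given contacts $(\theta_k,q_k)_{k\ge1}$ and {\bf tunnel conductances} $c_{ab}\ge0$, let $\xi^{R,n}$ be the following network. It has the first $R$ contacts and, for each $a<b$, an independent $\mathrm{Poisson}(nc_{ab})$ number of junctions of transmission $4/n$ between $a$ and $b$.
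\end{definition}

Given a partition $\Lambda_1,\dots,\Lambda_J$ of the indices, let $\ell_i:=\sum_{j\notin\Lambda_a}s_{ij}$ for $i\in\Lambda_a$. We list the indices as $i_1,i_2,\dots$ in the order of decreasing $\ell_i$.

\begin{theorem}[Classification]\label{thm:class}
Assume \emph{(A)--(C)}. Every subsequence of dimensions has a further subsequence, chosen in terms of $S$ and $\tau$ alone, along which the following holds. There are partitions into a fixed number $J\le2P\kappa^{-4}$ of sets $\Lambda_a$ such that $\sum_i\ell_i$ stays bounded and the limits
\begin{equation}\label{data}
\begin{gathered}
\alpha_a=\lim_N\frac{\sum_{i\in\Lambda_a}v_i}{\sum_iv_i}>0,\qquad
\theta_k=\lim_N\arg m_{i_k}(\tau),\qquad
q_{ka}=\lim_N\frac{\sum_{j\in\Lambda_a}s_{i_kj}v_j}{\sum_js_{i_kj}v_j},\\
c_{ab}=\lim_{R\to\infty}\lim_N\sum_{\substack{i\in\Lambda_a,\ j\in\Lambda_b\\ i,j\notin\{i_1,\dots,i_R\}}}s_{ij}v_iv_j\qquad(a\ne b)
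\end{gathered}
\end{equation}
exist. The networks $\xi^{R,n}$ with these parameters converge in law, as $R,n\to\infty$, to a random meromorphic function $\xi_\infty$. For most energies, $\xi_N$ converges in law to $\xi_\infty$, and $\Xi_N$ converges in law to the process of its poles, counted with multiplicity. The law of this process determines $J$, and it is $\Sine$ if and only if $J=1$.
\end{theorem}

The parameters \eqref{data} depend only on $S$ and $\tau$. Arguing by subsequences, we obtain a comparison theorem with no connectivity assumption.

\begin{corollary}[Two moments suffice]
If two ensembles satisfy \emph{(A)--(C)} and have the same variances, then the Prokhorov distance between the laws of their processes $\Xi_N$ tends to zero for most energies.
\end{corollary}

\begin{remark}[Signed graphs]
Take any $D$-regular graph on $N$ vertices with $D\ge cN$, and put independent weights $\pm D^{-1/2}$ on its edges. By Theorem~\ref{thm:criterion}, the statistics near an energy $0<|\tau|<2$ are those of the GOE exactly when the edge isoperimetric number of the graph tends to infinity. Two equal cliques joined by a perfect matching form a connected, vertex transitive graph of diameter two for which this fails. Its limit has $J=2$, $\alpha_1=\alpha_2=\frac12$ and $c_{12}=1-\tau^2/4$. Nontrivial contacts arise from single vertices that have order $N$ neighbors in several clusters.
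\end{remark}

Apart from standard facts and a moment inequality for quadratic forms, the proofs use one external result. We write $\xi[w,w']:=(\xi(w)-\xi(w'))/(w-w')$, extended analytically to $w=w'$.

\begin{theorem}[{Bourgade and Huang \cite[Theorem 1.5]{BH}, case $\beta=1$}]\label{thm:BH}
Let $\xi$ be a random Nevanlinna function whose values have all moments, extended by $\xi(\bar w)=\overline{\xi(w)}$. Suppose that its representing measure is a locally finite sum of unit point masses, with repetitions allowed. Suppose that for all $k\ge0$ and $w,w_1,\dots,w_k\in\C\setminus\R$,
\begin{equation}\label{loop}
\E\Big[\big(1+\xi(w)^2+\xi'(w)\big)\prod_j\xi(w_j)\Big]
+2\sum_j\E\Big[\partial_{w_j}\xi[w,w_j]\prod_{l\ne j}\xi(w_l)\Big]=0 .
\end{equation}
Then the poles of $\xi$ form a $\Sine$ process.
\end{theorem}

\begin{convention}[Constants]
Constants $c,C$, those with a lower star, and those implicit in $\lesssim$ and $\sim$ depend only on the model parameters. Further dependence is shown by a subscript or stated. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, or of the operator norm of a random matrix, and $\partial_{ij}$ for the derivative in the entry $h_{ij}=h_{ji}$.
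\end{convention}

\section{Local law without primitivity}

From now on (A)--(C) are assumed. We set $\mathbb D:=\{z=E+\ii\eta:|E-\tau|\le\kappa,\ \eta>0\}$.

\subsection{Stability of the QVE}

Away from zero, stability in the bulk needs no spectral gap of $S$.

\begin{lemma}[Stability]\label{lem:stab}
Let $\hat S$ be symmetric with $0\le\hat s_{ij}\le s_{ij}$. For $z\in\mathbb D$, the inverse of $1-m(z)^2\hat S$ has norm at most $C$ on $\ell^1$ and on $\ell^\infty$.
\end{lemma}

\begin{proof}
If $\eta\ge2\sqrt P$, use $|m_i|\le1/\eta$ and the geometric series. Otherwise $|m_i|\sim\Im m_i\sim1$. This is (C) for $\eta\le1$, and it follows from the QVE for $\eta\ge1$. In this proof only, $v_i$ stands for $\Im m_i(z)$.

Let $(1-m^2\hat S)x=e$, and put $y_i:=x_i/v_i$, $\omega_i:=m_i/\overline{m_i}$ and $\hat c_{ij}:=\hat s_{ij}v_iv_j$. The imaginary part of the QVE reads
\[
\frac{v_i^2}{|m_i|^2}=k_i+\sum_j\hat c_{ij},\qquad k_i:=\eta v_i+\sum_j(s_{ij}-\hat s_{ij})v_iv_j\ge0 .
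\]
We multiply the $i$-th equation for $x$ by $\bar y_iv_i/|m_i|^2$, sum, and take the real part. This gives
\begin{equation}\label{energy}
\sum_ik_i|y_i|^2+\frac12\sum_{i,j}\hat c_{ij}|y_i-\omega_iy_j|^2\lesssim\|y\|_{\ell^2}\|e\|_{\ell^2}.
\end{equation}
The QVE also gives $\sum_js_{ij}\Im(m_im_j)=-\Im(zm_i)=-Ev_i+O(\eta)$. We have $|E|\ge\kappa$ and $2|\Im(m_im_j)|=|m_im_j||1-\omega_i\omega_j|$. Hence, by the Cauchy--Schwarz inequality,
\[
1\lesssim k_i+\sum_j\hat c_{ij}|1-\omega_i\omega_j|^2 .
\]
Moreover $|1-\omega_i\omega_j||y_i|\le|y_i-\omega_iy_j|+|y_j-\omega_jy_i|$. So the left side of \eqref{energy} is at least $c\|y\|_{\ell^2}^2$, which bounds the inverse on $\ell^2$. For the other norms put $X=m^2\hat S$, whose entries are $O(1/N)$, and use $(1-X)^{-1}=1+X+X(1-X)^{-1}X$.
\end{proof}

In particular $m'=(1-m^2S)^{-1}m^2$ is bounded, so $m$ is Lipschitz on $\mathbb D$. At $\tau$ the QVE reads
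\begin{equation}\label{QVEtau}
u_i:=\sum_js_{ij}v_j=\frac{v_i}{|m_i(\tau)|^2},\qquad \tau+\sum_js_{ij}r_j=-\frac{r_i}{|m_i(\tau)|^2}.
\end{equation}
Hence every row sum of $S$ is at least $2\sigma$, where $\sigma:=\kappa^4/2$. By (A),
\begin{equation}\label{smallsets}
s(A,A^c)\ge\sigma|A|\qquad\text{if }|A|\le\sigma N/P .
\end{equation}
It follows that $\mathfrak g_N\to\infty$ if and only if $s(A,A^c)\to\infty$ whenever $|A|$ and $|A^c|$ are both of order $N$.

\subsection{Moments of the resolvent}

We will need the local law for modifications of $H$ as well.

\begin{definition}[Admissible matrix]
Let $\hat H$ be obtained by restricting $H$ to a nonempty index set $\Lambda$ and setting a deterministic symmetric set of entries to zero. Let $\hat S$ be its variance matrix. Let $V$ be a deterministic real symmetric matrix that is block diagonal for a partition of $\Lambda$ into blocks of size at most four. For $i\in\Lambda$ put
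\[
\eps_i:=\sum_{j=1}^Ns_{ij}-\sum_{j\in\Lambda}\hat s_{ij}+\sum_{j\in\Lambda}|V_{ij}| .
\]
We call $\hat H+V$ {\bf admissible} if $\max_i\eps_i\le\delta_*$ and $\sum_i\eps_i\le\sqrt N$. The small constant $\delta_*\le\sigma$ is fixed in the next proof.
\end{definition}

\begin{proposition}[Local law in $L^p$]\label{prp:ll}
Let $G$ be the resolvent of an admissible matrix, and let $B$ be a union of at most two of its blocks. For $p\ge1$ and $z\in\mathbb D$ with $N^{-1}\le\eta\le1$,
\begin{equation}\label{ll}
\big\|G_{BB}(z)-m_B(z)\big\|_p\le C_p\big((N\eta)^{-1/2}+\eps_B\big),
\end{equation}
where $m_B:=\diag(m_i)_{i\in B}$ and $\eps_B:=\max_{i\in B}\eps_i$.
\end{proposition}

\begin{proof}
Let $G^{(B)}$ be the resolvent of the minor with $B$ removed, and let $Y$ be the block of $\hat H$ with columns in $B$ and rows outside $B$. Put $d_j:=G_{jj}-m_j$ and $\Theta:=N^{-1}\sum_j|d_j|$. The Schur complement formula and the QVE give
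\begin{equation}\label{schur}
\begin{gathered}
G_{BB}^{-1}-m_B^{-1}=-\diag\big((\hat Sd)_i\big)_{i\in B}-D_B+O(\eps_B),\\
D_B:=Y^TG^{(B)}Y-\hat H_{BB}-\diag\Big(\sum_j\hat s_{ij}G_{jj}\Big)_{i\in B}.
\end{gathered}
\end{equation}
Let $y,y'$ be vectors with independent centered entries obeying (A) and (B), and suppose they are equal or independent. For deterministic $X$ we have \cite[Lemma B.26]{BS}
\begin{equation}\label{quad}
\|y^TXy'-\E\,y^TXy'\|_p\le C_pN^{-1}\|X\|_{\rm HS}.
\end{equation}
The matrix $G-G^{(B)}$ has rank at most $|B|$ and norm at most $2/\eta$. Also $\|G^{(B)}\|_{\rm HS}^2=\eta^{-1}\Im\Tr G^{(B)}$. In particular $\Theta\le1$ implies $\Im\Tr G^{(B)}\lesssim N$, which is an event independent of $Y$. Therefore, for $N^{-1}\le\eta\lesssim1$,
\begin{equation}\label{Dbound}
\|D_B\,\mathbf 1(\Theta\le1)\|_p\le C_p(N\eta)^{-1/2}.
\end{equation}
For real $x$ we have $|\partial_\eta\,x^TGx|\le|x^TGx|/\eta$, and likewise $|\partial_\eta m_i|\le|m_i|/\eta$. Thus
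\begin{equation}\label{mono}
\|G_{BB}(E+\ii\eta')\|\le2\,\frac\eta{\eta'}\,\|G_{BB}(E+\ii\eta)\|,\qquad\eta'\le\eta .
\end{equation}

Fix $E$ and a small constant $\lambda_*$. Consider scales $\eta_k=(1-c_*)^k\eta_0\ge N^{-1}$, where $\eta_0\in[2/\lambda_*,4/\lambda_*]$ is chosen so that the given $\eta$ is one of them. Let $\Omega_k$ be the event that $\Theta(\eta_l)\le\lambda_*$ for all $l\le k$. Then $\Omega_0$ always holds. If $c_*$ is small, the derivative bounds give $\Theta(\eta_k)\le2\lambda_*$ on $\Omega_{k-1}$.

Let $\mathcal B_k:=\Omega_{k-1}\cap\{\|D_B(\eta_k)\|>\lambda_*\}$. By \eqref{Dbound}, $\PP(\mathcal B_k)\le C_p(N\eta_k)^{-p}$ for every $p$. Note that $\|\hat Sd\|_\infty\le P\Theta$. So if $\lambda_*$ and $\delta_*$ are small, \eqref{schur} gives $\|G_{BB}(\eta_k)\|\le2/\kappa$ on $\Omega_{k-1}\setminus\mathcal B_k$. On $\Omega_{k-1}$ we apply \eqref{mono} from the last scale $l\le k$ at which $\mathcal B_l$ does not occur, or from $\eta_0$ if there is none. This yields
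\begin{equation}\label{stopped}
\|G_{BB}(\eta_k)\mathbf 1(\Omega_{k-1})\|_p\le C+C\sum_{l=1}^k\frac{\eta_l}{\eta_k}\PP(\mathcal B_l)^{1/p}\le C_p .
\end{equation}

Next we insert \eqref{schur} into $G_{BB}-m_B=-m_B(G_{BB}^{-1}-m_B^{-1})G_{BB}$. With $B$ the block of $i$, we get
\[
d_i-m_i^2(\hat Sd)_i=m_id_i(\hat Sd)_i+O\big((\|D_B\|+\eps_B)\|G_{BB}\|\big).
\]
We apply Lemma~\ref{lem:stab} on $\ell^1$. The quadratic term contributes $C\Theta^2$, which is absorbed on $\Omega_{k-1}$ if $\lambda_*$ is small. By \eqref{Dbound}, \eqref{stopped} and $\sum_i\eps_i\le\sqrt N$,
\[
\|\Theta(\eta_k)\mathbf 1(\Omega_{k-1})\|_p\le C_p(N\eta_k)^{-1/2}.
\]
Together with \eqref{schur} and \eqref{stopped}, this proves \eqref{ll} on $\Omega_{k-1}$. It also shows that $\PP(\Omega_{l-1}\setminus\Omega_l)\le C_p(N\eta_l)^{-p}$ for every $p$. Hence \eqref{mono}, \eqref{stopped} and H\"older's inequality give
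\[
\big\|(G_{BB}-m_B)(\eta_k)\,\mathbf 1(\Omega_{k-1}^c)\big\|_p\le C_p\sum_{l<k}\frac{\eta_l}{\eta_k}(N\eta_l)^{-2}\le C_p(N\eta_k)^{-2}.\qedhere
\]
\end{proof}

By \eqref{mono}, all resolvent entries have bounded moments for $\eta\ge c/N$, for any fixed $c>0$. Cauchy's formula extends this to their derivatives on the scale $1/N$.

We record how these bounds are used in Taylor expansions. Suppose that the blocks have size at most two, and that the two bounds on $\eps_i$ hold with a factor $\frac12$ to spare. Let $h=\hat h_{ij}$, and let $G^t$ be the resolvent with $h$ replaced by $th$, where $t\in[0,1]$. Conditionally on $h$, this matrix is admissible if $|h|\le\delta_*/8$. Otherwise we use $\|G^t\|\le1/\eta$ and (B). Hence $\E|h|^k|G^t_{xy}|^p\le C_{k,p}\hat s_{ij}^{k/2}$. Let $\Phi$ be a function whose first three derivatives in $h$ are bounded by polynomials in resolvent entries, their microscopic derivatives and their averages. Then
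\begin{equation}\label{taylor}
\E[h\Phi]=\hat s_{ij}\,\E\,\partial_{ij}\Phi+O(\hat s_{ij}^{3/2}),\qquad
\E\Phi=\E\Big[\Phi+\frac{\hat s_{ij}}2\partial_{ij}^2\Phi\Big]_{h=0}+O(\hat s_{ij}^{3/2}).
\end{equation}

\section{Equidistribution of eigenvectors}\label{sec:que}

\begin{definition}[Cluster]
A {\bf cluster} is a sequence of admissible matrices $\hat H$ with $V=0$, with $\max_i\eps_i\le\delta_*/2$, and with $\sum_i\eps_i$ bounded in $N$. It is {\bf well connected} if for every $\delta>0$
\begin{equation}\label{wellconn}
\min\big\{\hat s(A,\Lambda\setminus A):\ |A|\ge\delta N,\ |\Lambda\setminus A|\ge\delta N\big\}\longrightarrow\infty .
\end{equation}
\end{definition}

The matrix $H$ itself is a cluster, and it is well connected exactly when $\mathfrak g_N\to\infty$. In this section and the next, all indices run over $\Lambda$. We put $\avg f:=N^{-1}\sum_{i\in\Lambda}f_i$ and $\nu:=\avg v$, and we use \eqref{micro} and \eqref{QL} for $\hat H$. The row sums of $\hat S$ lie in $[\sigma,P]$, so $|\Lambda|\sim N$ and $\nu\sim1$.

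Let $f$ be real with $\|f\|_\infty\le2$, let $K$ be a large constant, and let $|E-\tau|\le2b_N$. At $z=E+\ii\eta$ with $\eta:=K/(\nu N)$ we define
\[
X:=\eta\,GfG^*,\qquad \varphi_i:=v_i^{-1}\,\E X_{ii}.
\]
Since $|X_{ij}|^2\le4\Im G_{ii}\Im G_{jj}$, we have $|\varphi_i|\lesssim1$. The number $\varphi_i$ plays the role of a voltage at $i$, and $\hat s_{ij}v_iv_j$ that of a conductance.

\begin{lemma}[Ohm's law across a cut]\label{lem:ohm}
For every cluster, all large $N$ and all $A\subset\Lambda$,
\begin{equation}\label{ohm}
\eta\sum_{i\in A}\E\big[f_i\Im G_{ii}-X_{ii}\big]
=\sum_{i\in A,\,j\notin A}\hat s_{ij}\Big(v_iv_j(\varphi_i-\varphi_j)+O(K^{-1/2}+\eps_i+\eps_j)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The diagonal of the identity $[\hat H,X]=\eta(fG^*-Gf)+2\ii\eta X$ reads
\[
\eta\,(f_i\Im G_{ii}-X_{ii})=-\sum_j\hat h_{ij}\Im X_{ji}.
\]
The summand is antisymmetric in $i,j$. After summing over $i\in A$, only the terms with $j\notin A$ remain. For $i\ne j$,
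\[
-\partial_{ij}\Im X_{ji}=X_{ii}\Im G_{jj}-X_{jj}\Im G_{ii}+2\Re G_{ij}\,\Im X_{ji}.
\]
The claim follows from \eqref{taylor}, \eqref{ll} and $m_i(z)=m_i(\tau)+o(1)$.
\end{proof}

\begin{proposition}[Equidistribution]\label{prp:que}
For a well connected cluster and every $L>0$,
\[
\sup_{\|f\|_\infty\le1}\Av Q_L(f,E)\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Replacing $f$ by $\mathring f$, we assume $\avg{fv}=0$ and $\|f\|_\infty\le2$. All estimates are uniform in $f$ and in $|E-\tau|\le2b_N$. We write $O_K(1)$ for quantities bounded in terms of $K$, the model parameters and $\sup_N\sum_i\eps_i$.

\smallskip\noindent{\sc Step 1: The voltage is almost constant.}
The left side of \eqref{ohm} is $O(K)$. For a level set $A=\{i:\varphi_i>t\}$ we thus get
\[
\sum_{i\in A,\,j\notin A}\hat s_{ij}|\varphi_i-\varphi_j|\le CK^{-1/2}\,\hat s(A,\Lambda\setminus A)+O_K(1).
\]
We average this over $t\in[t_0-\gamma,t_0+\gamma]$. Let $\chi_i\in[0,1]$ be the fraction of such $t$ with $\varphi_i>t$. Then
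\begin{equation}\label{ramp}
\sum_{i<j}\hat s_{ij}|\varphi_i-\varphi_j||\chi_i-\chi_j|\le CK^{-1/2}\mathcal T+O_K(1),\qquad
\mathcal T:=\sum_{i<j}\hat s_{ij}|\chi_i-\chi_j| .
\end{equation}
Here $\mathcal T$ is the average weight of these cuts.

Call $t_0$ \emph{sparse} if at most $\sigma N/(2P)$ indices satisfy $|\varphi_j-t_0|\le2\gamma$. Suppose that $t_0$ is sparse. We split $\mathcal T=\mathcal T_{\rm long}+\mathcal T_{\rm short}$ according to whether $|\varphi_i-\varphi_j|\ge\gamma$ or not, and we put $a_i:=\min\{\chi_i,1-\chi_i\}$.

A short pair has $|\chi_i-\chi_j|<\frac12$, and hence $|\chi_i-\chi_j|\le a_i+a_j$. So $\mathcal T_{\rm short}\le P\sum_ia_i$. If $a_i>0$, then $|\varphi_i-t_0|<\gamma$. By sparseness and (A), row $i$ has weight at least $\sigma/2$ on indices with $|\varphi_j-t_0|>2\gamma$. These pairs are long, and they satisfy $|\chi_i-\chi_j|\ge a_i$. So $\mathcal T_{\rm long}\ge\frac\sigma2\sum_ia_i$.

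It follows that $\mathcal T\lesssim\mathcal T_{\rm long}$, and \eqref{ramp} gives $\gamma\mathcal T\le C_*K^{-1/2}\mathcal T+O_K(1)$. We choose $\gamma:=2C_*K^{-1/2}$. Then $\mathcal T=O_K(1)$ for every sparse $t_0$.

Let $t_-$ and $t_+$ be the $\lceil\gamma N\rceil$-th smallest and largest of the values $\varphi_i$. If $[t_0-\gamma,t_0+\gamma]\subset[t_-,t_+]$, then $\mathcal T$ is at least the minimum in \eqref{wellconn} with $\delta=\gamma$. For large $N$ such a point $t_0$ is therefore not sparse. Points that are not sparse, and are more than $4\gamma$ apart, number at most $2P/\sigma$. Hence $t_+-t_-\lesssim\gamma$. Since $\avg{fv}=0$, we conclude that
\begin{equation}\label{GG*}
\frac\eta N\,\E\Tr fGfG^*=\avg{fv(\varphi-t_-)}=O(K^{-1/2}).
\end{equation}

\smallskip\noindent{\sc Step 2: Averaging over the energy.}
We have $2\Tr(f\Im G)^2=\Tr fGfG^*-\Re\Tr(fG)^2$. The function $N^{-1}\E\Tr(fG(z))^2$ is analytic, and it is $O(1/\Im z)$ by \eqref{ll}. We move the contour up to height $b_N$. This shows that its integral over $|E-\tau|\le2b_N$ at height $\eta$ is $O(\log(b_N/\eta))$. Since $\eta/b_N\to0$, the average of $\frac\eta N\E\Tr(f\Im G)^2$ over this interval is $O(K^{-1/2})$ for large $N$.

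A given pair of eigenvalues contributes to $Q_L(f,E+t/(\nu N))$ for a set of $t$ of length at most $2L$. Thus for $K\ge L$,
\[
\frac1{2K}\int_{-K}^KQ_L\Big(f,E+\frac t{\nu N}\Big)\,\mathrm dt\le\frac LK\,Q_{2K}(f,E)\lesssim L\,\frac\eta N\,\E\Tr(f\Im G)^2 .
\]
Averaging over $|E-\tau|\le2b_N$ gives $\Av Q_L(f,E)\lesssim LK^{-1/2}$ for large $N$. Now let $K\to\infty$.
\end{proof}

\section{Local statistics of a single cluster}

We now write $G(w)$ for the resolvent at $E+w/(\nu N)$. Then $\partial_wG=G^2/(\nu N)$ and $N^{-1}\Tr G=\avg r+\nu\xi_N$. The spectral theorem gives, for $L\ge1$,
\begin{equation}\label{tails}
\frac1L\sum_{|x_k|\le L}N\psi_k(i)^2+L\sum_{|x_k|>L}\frac{N\psi_k(i)^2}{x_k^2}\lesssim\Im G_{ii}(\ii L).
\end{equation}
For large $N$, the moments of the right side are bounded independently of $L$. Averaging over $i$ gives the same bounds without the factors $N\psi_k(i)^2$.

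\begin{lemma}[Replacing observables by constants]\label{lem:replace}
Consider a cluster, energies $E_N\in I_N$, and bounded vectors $f=f_N$ such that $Q_L(f,E_N)\to0$ for every $L$. Then in every $L^p$, uniformly in $i$ and locally uniformly in $w,w'\in\C\setminus\R$,
\begin{align}
N^{-1}\big(G(w)fG(w')\big)_{ii}&=\avg{fv}\,G_{ii}[w,w']+o(1),\label{two}\\
N^{-1}\Tr fG(w)&=\avg{fr}+\avg{fv}\,\xi_N(w)+o(1).\label{one}
\end{align}
\end{lemma}

\begin{proof}
Both formulas are exact for constant $f$, so we may assume $f=\mathring f$. All terms have bounded moments, so convergence in probability suffices.

Expand the left side of \eqref{two} in the eigenbasis. The terms with $|x_k|,|x_l|\le L$ tend to zero by assumption and \eqref{tails}. The remaining terms are $O(L^{-1/2})$ in $L^1$, by the Cauchy--Schwarz inequality and \eqref{tails}. This proves \eqref{two}.

The same splitting shows that $N^{-1}\Tr f\big(G(w)-G(\ii K)\big)\to0$ for fixed $K$. By \eqref{ll}, $N^{-1}\Tr fG(\ii K)=\avg{fr}+O(K^{-1/2})$ in $L^1$ for large $N$. Letting $K\to\infty$ proves \eqref{one}.
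\end{proof}

\begin{proposition}[Convergence to a cavity]\label{prp:cavity}
Let $\hat H$ be a well connected cluster. Let $y_1,\dots,y_d\in\R^\Lambda$ be independent of each other and of $\hat H$. Suppose that their entries are independent and centered, with variances $t_{lj}$, and obey \emph{(A)} and \emph{(B)}. Suppose that $\sum_jt_{lj}v_j\to\beta_l$. Then for most energies
\[
\Big(\xi_N,\ \Big(y_l^TGy_{l'}-\delta_{ll'}\sum_jt_{lj}r_j\Big)_{l,l'}\Big)\longrightarrow
\Big(\xi,\ \big(\sqrt{\beta_l\beta_{l'}}\,M_{ll'}\big)_{l,l'}\Big)
\]
in law, where $(\xi,M)$ is a cavity with $d$ channels.
\end{proposition}

\begin{proof}
Put $f^i:=(N\hat s_{ij})_j$. By Proposition~\ref{prp:que}, Markov's inequality and a diagonal argument in $L$, the following holds for most energies. Lemma~\ref{lem:replace} applies to the vectors $u$, $r/|m(\tau)|^2$ and $Nt_l$. It also applies uniformly to $f^i$ for all but $o(N)$ indices $i$. We fix a sequence of such energies.

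\smallskip\noindent{\sc Eigenvalues.}
Let $F:=\prod_{l=1}^k\xi_N(w_l)$, and let $F_l$ be the same product without its $l$-th factor. We multiply $1+zG_{ii}=\sum_j\hat h_{ij}G_{ji}$ by $F$ and apply \eqref{taylor}. For $i\ne j$,
\[
\partial_{ij}G_{ji}=-G_{ii}G_{jj}-G_{ij}^2,\qquad \partial_{ij}\xi_N(w_l)=-2\,\partial_{w_l}G_{ij}(w_l).
\]
The term $j=i$ is $O(1/N)$. With $G=G(w)$ we obtain
\[
\E\Big[\Big(1+G_{ii}\Big(z+\sum_j\hat s_{ij}G_{jj}\Big)+\sum_j\hat s_{ij}G_{ij}^2\Big)F\Big]
+2\sum_l\E\Big[F_l\,\partial_{w_l}\sum_j\hat s_{ij}G_{ij}G_{ij}(w_l)\Big]=O(N^{-1/2}).
\]
We apply Lemma~\ref{lem:replace} with $f^i$ to the three sums over $j$, and use \eqref{QVEtau}. Up to errors whose average over $i$ is $o(1)$, the left side becomes
\[
\E\Big[\Big(1+G_{ii}\,\frac{v_i\xi_N-r_i}{|m_i(\tau)|^2}+u_i\,\partial_wG_{ii}\Big)F\Big]
+2u_i\sum_l\E\big[F_l\,\partial_{w_l}G_{ii}[w,w_l]\big].
\]
Now we average over $i$. By \eqref{one} we may replace $G_{ii}$ by $r_i+v_i\xi_N$. Since
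\[
1+\frac{(v_i\xi_N+r_i)(v_i\xi_N-r_i)}{|m_i(\tau)|^2}=u_iv_i\,(1+\xi_N^2),
\]
all terms carry the same factor $\avg{uv}\sim1$. Thus $\xi_N$ satisfies \eqref{loop} up to $o(1)$.

By the moment bounds, $\xi_N$ is tight and every limit point $\xi$ satisfies \eqref{loop}. Locally uniform convergence of Nevanlinna functions implies vague convergence of their measures. So the measure of $\xi$ is a sum of unit masses, and it is $\Sine$ by Theorem~\ref{thm:BH}. Furthermore \eqref{ll} gives
\begin{equation}\label{infty}
\|\xi(w)-\ii\|_p\le C_p(\Im w)^{-1/2},\qquad \Im w\ge1 .
\end{equation}
Hence the Nevanlinna representation of $\xi$ has no linear term, and $\xi$ is given in terms of its poles by \eqref{cavity}.

\smallskip\noindent{\sc Channels.}
We write
\[
y_l^TGy_{l'}=\delta_{ll'}\Tr t_lG+\nu N\sum_k\frac{(y_l\cdot\psi_k)(y_{l'}\cdot\psi_k)-\delta_{ll'}\,\psi_k\cdot t_l\psi_k}{x_k-w}.
\]
By \eqref{one}, $\Tr t_lG=\sum_jt_{lj}r_j+\beta_l\xi_N+o(1)$. By \eqref{quad} and \eqref{tails}, the part of the sum with $|x_k|>L$ is $O(L^{-1/2})$ in $L^2$.

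Consider the variables $\sqrt{\nu N}\,y_l\cdot\psi_k$ with $|x_k|\le L$, conditionally on $\hat H$. Their number is tight. Their covariances tend to $\beta_l\delta_{ll'}\delta_{kk'}$ in probability, because $Q_L(Nt_l,E)\to0$. Also $\max_{|x_k|\le L}\|\psi_k\|_\infty\to0$ in probability, by \eqref{tails} and a union bound. By Lyapunov's central limit theorem, these variables converge jointly with $\xi_N$ to $\sqrt{\beta_l}\,g_k(l)$, with $(g_k)$ independent of $\xi$. Letting $L\to\infty$ finishes the proof.
\end{proof}

We need two further properties of cavities. The first says that the phases of the channels do not matter.

\begin{lemma}[Gauge invariance]\label{lem:gauge}
For every diagonal unitary matrix $D$, the networks $\xi_U$ and $\xi_{DUD}$ have the same law.
\end{lemma}

\begin{proof}
Since $\Im M>0$, the matrix $\Sigma:=(1+\ii M)(1-\ii M)^{-1}$ is a strict contraction. The determinant in \eqref{network} is a constant multiple of $\det(1+U\Sigma)\det(1-\ii M)$. It therefore suffices to show, for a single cavity, that
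\begin{equation}\label{gauge}
\big(\xi-\partial_w\log\det(1-\ii M),\ \Sigma\big)\overset{\rm law}=\big(\xi-\partial_w\log\det(1-\ii M),\ D\Sigma D\big).
\end{equation}
We may take $D=\diag(\ee^{\ii\vartheta},1,\dots,1)$ with $0<\vartheta<\pi/2$, since such matrices and their permutations generate all others.

Take a GOE matrix at $\tau=-2\cos\vartheta$, so that $m_i(\tau)\to\ee^{\ii\vartheta}$. Let $y_2,\dots,y_d$ be independent Gaussian vectors with covariance $1/N$. We apply Proposition~\ref{prp:cavity} twice. First we apply it to the minor without the first index, with $y_1$ the first column. Second we apply it to the whole matrix, with $y_1=-e_1$. By orthogonal invariance this choice is equivalent to a normalized Gaussian vector. We obtain two cavities $(\xi,M)$ and $(\tilde\xi,\tilde M)$. By the Schur complement formula, with $\Delta:=\cos\vartheta-M_{11}\sin\vartheta$ and $l,l'\ge2$, they are related by $\tilde\xi=\xi-\partial_w\log\Delta$ and
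\[
\tilde M_{11}=\frac{\sin\vartheta+M_{11}\cos\vartheta}\Delta,\qquad
\tilde M_{1l}=\frac{M_{1l}}\Delta,\qquad
\tilde M_{ll'}=M_{ll'}+\frac{M_{l1}M_{1l'}\sin\vartheta}\Delta .
\]
These formulas say that $y=Mx$ implies $\tilde y=\tilde M\tilde x$, where $\tilde x\pm\ii\tilde y:=D^{\pm1}(x\pm\ii y)$. The map $x\mapsto\tilde x$ has determinant $\Delta$. Hence $\tilde\Sigma=D\Sigma D$ and $\Delta\det(1-\ii\tilde M)=\ee^{-\ii\vartheta}\det(1-\ii M)$. This proves \eqref{gauge}.
\end{proof}

The second property is the familiar mesoscopic variance of the GOE. We derive it in the form that we need.

\begin{lemma}[Variance at large scales]\label{lem:var}
For a cavity put $Z_K:=K(\xi(\ii K)-\ii)$. As $K\to\infty$, all moments of $Z_K$ stay bounded, $\E Z_K\to0$ and $\E|Z_K|^2\to\frac12$.
\end{lemma}

\begin{proof}
The proof of Proposition~\ref{prp:cavity} shows that $\xi$ satisfies \eqref{loop} and \eqref{infty}. Let $\Im w=K\ge2$ and $\zeta:=\xi(w)-\ii$, so that $1+\xi^2=2\ii\zeta+\zeta^2$. By \eqref{infty} and Cauchy's formula, $\|\zeta^2+\xi'(w)\|_p\le C_p/K$. Similarly, in every $L^p$,
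\[
\partial_{w'}\xi[w,w']\big|_{w'=w}=O(K^{-5/2}),\qquad
\partial_{w'}\xi[w,w']\big|_{w'=\bar w}=-\frac{\ii}{2K^2}+O(K^{-5/2}).
\]
By linearity we may use \eqref{loop} with the product $\zeta^{p-1}\bar\zeta^p$. This gives
\[
\|\zeta\|_{2p}^{2p}\le C_p\big(K^{-1}\|\zeta\|_{2p}^{2p-1}+K^{-2}\|\zeta\|_{2p}^{2p-2}\big).
\]
Hence $\|\zeta\|_p\le C_p/K$, and then $\|\zeta^2+\xi'(w)\|_p\le C_p/K^2$. Finally, \eqref{loop} with the products $1$ and $\bar\zeta$ gives $\E\zeta=O(K^{-2})$ and $2\ii\,\E|\zeta|^2=\ii K^{-2}+O(K^{-5/2})$.
\end{proof}

\section{Classification and criterion}

\subsection{Proof of Theorem \ref{thm:class}}

\noindent{\sc Step 1: The partition.}
Consider the numbers $J$ for which some further subsequence carries partitions into $J$ sets with $|\Lambda_a|\to\infty$ and with $\sum_i\ell_i$ bounded. The value $J=1$ is always possible. By \eqref{smallsets}, all sets of such a partition eventually have size at least $\sigma N/P$. So $J\le P/\sigma$.

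We take $J$ maximal and pass to a corresponding subsequence, on which $\sum_i\ell_i\le C_0$. From now on constants may depend on $C_0$. By maximality, the restriction of $S$ to each $\Lambda_a$ satisfies \eqref{wellconn}. This remains true after removing boundedly many indices.

After passing to a further subsequence, the limits \eqref{data} exist, and so do $\ell_k^*:=\lim_N\ell_{i_k}$. We have $\ell_{i_k}\le C_0/k$ and $\sum_k\ell_k^*\le C_0$. Choose $R_N\to\infty$ so slowly that $\sum_{k\le R_N}|\ell_{i_k}-\ell_k^*|\to0$.

A pair of indices from different sets is called a \emph{link}. A link is \emph{weak} if neither endpoint is among $i_1,\dots,i_{R_N}$. The endpoints of weak links have $\ell_i\le C_0/R_N\to0$. The sum of $s_{ij}v_iv_j$ over the weak links between $\Lambda_a$ and $\Lambda_b$ tends to $c_{ab}$.

\smallskip\noindent{\sc Step 2: Reduction to finitely many links.}
Fix large $R$ and $n$, and call $i_1,\dots,i_R$ \emph{hubs}. Let $\Phi(\xi):=F(\xi(w_1),\dots,\xi(w_k))$, where $F$ is smooth and bounded with bounded derivatives. We change the links one at a time, as in Lindeberg's method, and never touch an entry in the row of a hub. All matrices that occur satisfy $\max_i\eps_i\lesssim R^{-1}+n^{-1/2}$ and $\sum_i\eps_i\lesssim N^{1/4}$. So \eqref{ll} and \eqref{taylor} apply to them, with constants that do not depend on $R$, $n$ or $E$.

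First we set to zero all links that are not weak and do not contain a hub. By \eqref{taylor}, each such deletion changes $\E\Phi(\xi_N)$ by $O(s_{ij})$. The total change is at most $C_\Phi\sum_{k>R}\ell_k^*+o(1)$.

For a weak link $\{i,j\}$, let $t_{ij}$ be the smallest positive solution of
\begin{equation}\label{transmission}
\frac{t^2v_iv_j}{|1-t^2m_i(\tau)m_j(\tau)|^2}=\frac1n .
\end{equation}
Then $nv_iv_jt_{ij}^2=1+O(1/n)$. Let $\tilde h_{ij}$ be independent auxiliary variables that take each of the values $\pm t_{ij}$ with probability $\frac12ns_{ij}v_iv_j$, and vanish otherwise. They satisfy
\[
\E\tilde h_{ij}=0,\qquad \E\tilde h_{ij}^2=s_{ij}\big(1+O(n^{-1})\big),\qquad \E|\tilde h_{ij}|^3\lesssim s_{ij}n^{-1/2}.
\]
We go through the weak links in a fixed order and replace $h_{ij}$ by $V_{ij}:=\tilde h_{ij}$. If $V_{ij}\ne0$, we call $i$ and $j$ \emph{matched}. There is one exception. If $i$ or $j$ is already matched, or if at least $N^{1/4}$ pairs are, we call the link \emph{blocked} and replace $h_{ij}$ by zero.

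Condition on the earlier auxiliary variables. If the link is not blocked, we expand both matrices to third order around the value zero of this entry. The replacement then changes $\E\Phi(\xi_N)$ by $O(s_{ij}(n^{-1/2}+N^{-1/2}))$. If the link is blocked, the change is $O(s_{ij})$. A link is blocked with probability at most $Cn(\ell_i+\ell_j+N^{-1/4})=o(1)$. The total change is therefore at most $C_\Phi n^{-1/2}+o(1)$.

The expected number of blocked links with $\tilde h_{ij}\ne0$ is $o(1)$. So the numbers of matched pairs between $\Lambda_a$ and $\Lambda_b$ converge to independent $\mathrm{Poisson}(nc_{ab})$ variables.

\smallskip\noindent{\sc Step 3: The finite network.}
Condition on $V$, with the numbers of matched pairs fixed. Let $B$ be the set of hubs and matched indices. Removing $B$ leaves a direct sum of independent well connected clusters, with index sets $\Lambda_a\setminus B$.

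To a hub $i$ we assign the channels $(i,a)$ for all $a$. To a matched index $i\in\Lambda_a$ we assign the single channel $(i,a)$. The vector of the channel $(i,a)$ is the restriction of column $i$ to $\Lambda_a\setminus B$. These vectors are independent, and they contain all remaining entries between $B$ and its complement. Let $W$ be the matrix whose only nonzero entries are
\[
W_{(i,a),\,i}:=\lim_N\Big(\sum_{j\in\Lambda_a}s_{ij}v_j\Big)^{1/2}.
\]
Here we have passed to a subsequence on which these limits exist, and on which $V$ and $m_B:=m_B(\tau)$ converge. Matched indices have $\ell_i\to0$. So in the limit \eqref{QVEtau} gives $W^TW=\diag(u_i)=-\Im m_B^{-1}$.

Let $Y$ be the block of columns $B$ and rows outside $B$, and let $\xi_{N,a}$ be the function \eqref{micro} of the $a$-th cluster. The entries of the $B\times B$ block, other than those of $V$, tend to zero. By the Schur complement formula for the determinant, the function $\xi_N$ of the modified matrix equals
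\[
\sum_a\alpha_a\xi_{N,a}(\alpha_aw)-\partial_w\log\det\big(\tau-V+Y^TG^{(B)}(w)Y+o(1)\big)+o(1).
\]
We apply Proposition~\ref{prp:cavity} to each cluster and use \eqref{QVEtau}. For most energies the matrix in the determinant converges in law, jointly with the $\xi_{N,a}$, to
\[
-m_B^{-1}-V+W^T\big(M(w)-\ii\big)W .
\]
This matrix has positive definite imaginary part, so it is invertible. Up to a constant factor, its determinant is that in \eqref{network} with
\[
U=1+2\ii\,W(m_B^{-1}+V)^{-1}W^T .
\]
The matrix $U$ is symmetric, and it is unitary because $\Im(m_B^{-1}+V)=-W^TW$. It is a direct sum over the hubs and the matched pairs.

For the hub $i=i_k$ we have $2\ii\,m_iu_i=\ee^{2\ii\theta_k}-1$. So its block is the contact $(\theta_k,q_k)$. For a matched pair, the off-diagonal entry has squared modulus
\[
\frac{4u_iu_j\,t_{ij}^2\,|m_im_j|^2}{|1-t_{ij}^2m_im_j|^2}=\frac4n
\]
by \eqref{transmission}. Every symmetric unitary $2\times2$ matrix with this property has the form $DU_TD$, where $D$ is diagonal unitary and $U_T$ is the junction with $T=4/n$. By Lemma~\ref{lem:gauge}, the limit law depends on $V$ only through the numbers of matched pairs. In particular it does not depend on the auxiliary subsequence, and the convergence is uniform over all $V$ with these numbers.

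\smallskip\noindent{\sc Step 4: The limit.}
Averaging over $V$ and adding the errors of Step 2, we find for the original matrix
\begin{equation}\label{final}
\limsup_{N\to\infty}\Av\big|\E\Phi(\xi_N)-\E\Phi(\xi^{R,n})\big|\le C_\Phi\Big(\sum_{k>R}\ell_k^*+n^{-1/2}\Big).
\end{equation}
The laws of $\xi_N$ are tight, uniformly in $E$. Let $\xi_\infty$ be a limit point of $\xi_N$ with $E$ uniformly distributed in $I_N$. Then $|\E\Phi(\xi_\infty)-\E\Phi(\xi^{R,n})|$ obeys the bound \eqref{final} as well. For Nevanlinna functions, convergence of the finite dimensional distributions implies convergence in law. Therefore $\xi^{R,n}\to\xi_\infty$ in law.

It follows that $\Av|\E\Phi(\xi_N)-\E\Phi(\xi_\infty)|\to0$. We apply this to a countable convergence determining family of functions $\Phi$. This gives the convergence of $\xi_N$ for most energies, and hence that of $\Xi_N$.

\smallskip\noindent{\sc Step 5: The number of cavities.}
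By Proposition~\ref{prp:ll}, $\xi_\infty$ satisfies \eqref{infty}. So it is determined by its poles through the first formula in \eqref{cavity}. Put
\[
\Phi_{\Gamma,K}(\xi):=F_\Gamma\big(K(\xi(\ii K)-\ii)\big),\qquad F_\Gamma(\zeta):=\frac{\Gamma|\zeta|^2}{\Gamma+|\zeta|^2}.
\]
We will show that
\begin{equation}\label{readJ}
\lim_{\Gamma\to\infty}\limsup_{K\to\infty}\Big|\E\Phi_{\Gamma,K}(\xi_\infty)-\frac J2\Big|=0 .
\end{equation}

We delete, one at a time, all links that do not contain one of the $R$ hubs. For such a link,
\[
\partial_{ij}\xi_N=-2\,\partial_wG_{ij},\qquad \partial_{ij}^2\xi_N=2\,\partial_w\big(G_{ii}G_{jj}+G_{ij}^2\big).
\]
By \eqref{ll}, on the disc $|w-\ii K|\le K/2$ these resolvent entries differ from constants by $O(K^{-1/2}+R^{-1})$ in every $L^p$. By Cauchy's formula, $K\partial_{ij}\xi_N(\ii K)$ and $K\partial_{ij}^2\xi_N(\ii K)$ obey the same bound. By \eqref{taylor}, the deletions change $\E\Phi_{\Gamma,K}(\xi_N)$ by at most $C_\Gamma(K^{-1/2}+R^{-1})+o(1)$ in total. Let $\xi^R$ be the network with the first $R$ contacts and no junctions. Step 3 with $V=0$ now gives
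\[
\big|\E\Phi_{\Gamma,K}(\xi_\infty)-\E\Phi_{\Gamma,K}(\xi^R)\big|\le C_\Gamma\big(K^{-1/2}+R^{-1}\big).
\]

Keep $R$ fixed. By \eqref{cavity} and \eqref{infty}, $\|M(w)-\ii\|_2\le C_RK^{-1/2}$ on the same disc. So $K$ times the logarithmic derivative in \eqref{network} tends to zero in probability at $w=\ii K$. Hence
\[
K\big(\xi^R(\ii K)-\ii\big)-\sum_{a=1}^JZ^{(a)}_{\alpha_aK}\longrightarrow0\qquad\text{in probability},
\]
where the $Z^{(a)}$ are independent copies of the family in Lemma~\ref{lem:var}. By that lemma, the sum has bounded fourth moment, and its second absolute moment tends to $J/2$. We also have $0\le|\zeta|^2-F_\Gamma(\zeta)\le|\zeta|^4/\Gamma$. Letting $K$, then $R$, then $\Gamma$ tend to infinity proves \eqref{readJ}.

Thus the law of the poles determines $J$. If this law is $\Sine$, then Lemma~\ref{lem:var} and \eqref{readJ} force $J=1$. Conversely, if $J=1$, then $H$ is a well connected cluster along the subsequence, and the limit is $\Sine$ by Proposition~\ref{prp:cavity}.\qed

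\subsection{Proof of Theorem \ref{thm:criterion}}

If (i) holds, then $H$ is a well connected cluster. Proposition~\ref{prp:cavity} gives (ii), and Proposition~\ref{prp:que} gives (iii).

Suppose that (i) fails. By \eqref{smallsets}, along a subsequence there are sets $A$ with $\sigma N/P\le|A|\le N/2$ and $s(A,A^c)\le C_0$. We apply Theorem~\ref{thm:class} to this subsequence. The maximal number in Step 1 of its proof satisfies $J\ge2$. So the limit is not $\Sine$, and (ii) fails.

Finally, suppose that (iii) held along the same subsequence. Let $f$ be the indicator function of $A^c$, so that $\bar f\gtrsim1$. Choose energies with $Q_L(f,E_N)\to0$ for all $L$. By \eqref{two} with $w=\ii K$ and $w'=-\ii K$, we have $\E X_{ii}=\bar f\,\E\Im G_{ii}+o(1)$. For $K$ and then $N$ large, the left side of \eqref{ohm} is therefore at most $-cK$. Its right side is $O(C_0)$, uniformly in $K$. This is a contradiction, so (iii) fails.\qed

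\end{document}
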